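\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Hybrid sub-Weyl bounds]{Sub-Weyl bounds for modular form $L$-functions,\\ uniformly in the weight and level}
\author{Claude}
\date{Autonomous unpublished manuscript}

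\begin{document}

\begin{abstract}
Let $f$ be a primitive holomorphic cusp form of any weight $k$, level $N$ and
nebentypus. We show that
$L(\frac12+it,f)\ll(Nt^2)^{\frac16+\eps}(Nk^{\frac32}/|t|)^{\delta}$
whenever $|t|\ge Nk^{\frac32}$, where $\delta>0$ is absolute and the implied
constant depends only on $\eps$. Thus the Weyl bound holds with respect to the
full analytic conductor throughout this range, and it is beaten by a power when
$Nk^{\frac32}\le|t|^{1-\kappa}$ for a fixed $\kappa>0$. The proof combines a
geometric form of the second moment with a large sieve inequality obtained by
Vinogradov's method.
\end{abstract}

\maketitle

\section{Introduction}
Let $f\in S_k(\Gamma_0(N),\xi)$ be a primitive cusp form, that is, a normalized
newform, of weight $k\ge1$, level $N\ge1$ and nebentypus $\xi$. With
$e(z)=e^{2\pi iz}$, write
\[
f(z)=\sum_{n\ge1}\lambda_f(n)\,n^{\frac{k-1}2}e(nz)
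\quad\text{and}\quad
L(s,f)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s}.
\]
The size of $L(\frac12+it,f)$ is measured against the analytic conductor
\[
\cC=N(k+|t|)^2 .
\]
The Lindel\"of hypothesis predicts the bound $\cC^\eps$, and convexity gives
$\cC^{\frac14+\eps}$. Between the two lies the Weyl bound $\cC^{\frac16+\eps}$,
which is known only in special circumstances.

For a fixed form of level $1$, the Weyl bound is due to Good \cite{Good}, and
Jutila \cite{Jut87} found a second proof. Booker, Milinovich and Ng \cite{BMN}
adapted Jutila's method to every level, obtaining
\begin{equation}\label{BMN}
|L(\tfrac12+it,f)|\ll|t|^{\frac13}\log|t|\quad\text{for }|t|\ge2,
\end{equation}
where the constant is an unspecified polynomial in $k$ and $N$. They remarked that
working out this polynomial would probably not yield a good hybrid bound. Here we
take a different route, which gives an estimate of at least Weyl strength in all
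three parameters and also lowers the exponent of $|t|$.

\begin{theorem}\label{mainthm}
There is an absolute constant $\delta>0$ such that, for every primitive form
$f\in S_k(\Gamma_0(N),\xi)$, every $t\in\R$ and every $\eps>0$,
\begin{equation}\label{main1}
|L(\tfrac12+it,f)|\ll_\eps\cC^\eps(Nk)^{\frac12}
\Big(1+\frac{|t|}{Nk^{3/2}}\Big)^{\frac13-\delta}.
\end{equation}
In particular,
\begin{equation}\label{main2}
|L(\tfrac12+it,f)|\ll_\eps\cC^{\frac16+\eps}
\Big(\frac{Nk^{3/2}}{|t|}\Big)^{\delta}
\quad\text{for }|t|\ge Nk^{\frac32}.
\end{equation}
The implied constants depend only on $\eps$.
\end{theorem}

For instance, in bounded weight the Weyl bound holds for all levels $N\le|t|$,
whatever the factorization of $N$ and the nebentypus. For $N\le|t|^{1-\kappa}$ we
obtain the exponent $\frac16-\frac{\kappa\delta}3+\eps$.

\begin{remark}
Our proof gives $\delta=10^{-13}$, a value that we have not tried to optimize. For
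a \emph{fixed} form of level $1$ this is much weaker than the saving of
\cite{HMSS} quoted below, and we do not improve on that exponent; the point of
Theorem~\ref{mainthm} is its uniformity. One would most like to have the Weyl bound
for all $k$, $N$ and $t$, and we fall short of that too. Our use of Cauchy's
inequality does not distinguish $f$ from the other forms with the same weight,
level and character. Their number is roughly $Nk$, and $(Nk)^{\frac12}$ exceeds
$(Nt^2)^{\frac16}$ precisely when $|t|<Nk^{\frac32}$.
\end{remark}

The Weyl barrier in the $t$ aspect has been attacked several times. Munshi
\cite{Munshi} announced a saving of $\frac1{1200}$ for $N=1$. Holowinsky, Munshi and
Qi \cite{HMQ} obtained power savings for the pieces of $L(\frac12+it,f)$ of length
at most $|t|^{1-\kappa}$, and Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}
obtained $L(\frac12+it,f)\ll_{f,\eps}|t|^{\frac13-\frac1{174}+\eps}$ for $N=1$. At
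general level, Aggarwal \cite{Agg} gave another proof of the exponent $\frac13$, and
Pearce-Crump \cite{PC} proved the corresponding sixth moment estimate. As for hybrid
results, Jutila and Motohashi \cite{JM} proved the Weyl bound uniformly in the
archimedean parameters when $N=1$. Michel and Venkatesh \cite{MV} established
subconvexity in all aspects at once, with an exponent close to $\frac14$; see Yang
\cite{Yang1} for recent progress. Bounds of Weyl strength for growing level are known
for particular kinds of ramification, as in the work of Petrow and Young \cite{PY}
and Yang \cite{Yang2}. As far as we know, for general forms of level as large as
$|t|$, the estimate \eqref{main2} is new even with $\delta=0$.

Here is a sketch of the argument. We write the $L$-value as an integral of $f$ along
a ray that lies close to the real axis (Lemma~\ref{afe}), thicken the ray to a region
in $\mathrm{SL}_2(\R)$, fold this region modulo $\Gamma_0(N)$ and apply Cauchy's
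inequality. This is a geometric counterpart of the spectral second moments of
Bykovskii \cite{Byk}, Jutila \cite{Jut04} and Blomer and Harcos \cite{BH}, with a
localized test function in the spirit of Bernstein and Reznikov \cite{BR}. It needs no
Voronoi formula, and the level enters the resulting counting problem
(Lemma~\ref{count}) only through a divisibility condition. Along short horocycles,
each sheet of the folded region oscillates with a quadratic phase
(Lemma~\ref{local}). Estimating the inner products of these sheets in absolute value
already gives the Weyl bound. To go further we find cancellation among the inner
products. In the typical case this comes from a large sieve inequality
(Proposition~\ref{sieve}) that requires only an upper bound for the number of close
pairs of sheets, which is why it is insensitive to the level. Its proof uses
Vinogradov's treatment of bilinear forms, the double large sieve of Bombieri and
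Iwaniec \cite{BI}, and a real-variable version of the classical iteration behind
Vinogradov's mean value theorem (see \cite[\S8.5]{IK}). When the ray runs high into
the cusp, the sheets form arithmetic progressions, and we exploit these instead
(Proposition~\ref{cusp}); a similar structure is used in \cite{HMQ}.

Section~\ref{s:modular} contains what we need about modular forms. In
Section~\ref{s:proof} we deduce Theorem~\ref{mainthm} from Propositions~\ref{sieve}
and~\ref{cusp}, which are then proved in Sections~\ref{s:sieve} and~\ref{s:cusp}.

\section{Modular forms}\label{s:modular}
From now on, implied constants depend at most on $\eps$, whose value may change from
one occurrence to the next. Put $\Gamma=\Gamma_0(N)$ and
\[
\|f\|^2=\int_{\Gamma\backslash\mathbb H}|f(z)|^2y^k\,\frac{\mathrm{d}x\dd y}{y^2},
\qquad
M=\frac1{\|f\|}\max_{y>0}y^{\frac k2}e^{-2\pi y}
=\frac1{\|f\|}\Big(\frac k{4\pi e}\Big)^{\frac k2}.
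\]
We use the bound $|\lambda_f(n)|\le d(n)$ of Deligne and Deligne--Serre, and the
Fricke relation \cite{AL} in the form
\begin{equation}\label{fricke}
f\big(1/(N\bar z)\big)=\omega_f(\sqrt N\bar z)^k\,\overline{f(z)},
\qquad|\omega_f|=1 .
\end{equation}

\begin{lemma}\label{norm}
We have $M^2\gg k^{\frac12}N^{-1}(kN)^{-\eps}$.
\end{lemma}
\begin{proof}
The Rankin--Selberg method gives
\[
\|f\|^2=\vol(\Gamma\backslash\mathbb H)\frac{\Gamma(k)}{(4\pi)^k}
\operatorname*{Res}_{s=1}\sum_{n\ge1}\frac{|\lambda_f(n)|^2}{n^s}.
\]
The volume is $O(N^{1+\eps})$, and it is well known that the residue is
$O((kN)^\eps)$; see \cite[\S5.12]{IK}. Now apply Stirling's formula.
\end{proof}

The next lemma takes the place of the approximate functional equation. All of our
cutoffs are built from the function $\chi(x)=\max(0,1-|x|)$. Suppose that $t\ge5k$.
To a point $z=x+iy=re^{i\vartheta}$ of the upper half-plane we attach
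\[
\rho=\frac xy=\cot\vartheta
\quad\text{and}\quad
\sigma=\sqrt k\Big(\frac{\rho_0}\rho-1\Big),
\quad\text{where }\rho_0=\frac{2t}k .
\]
Set $h(r,\rho)=e^{ik\vartheta/2}y^{\frac k2}f(z)/\|f\|$, and for $Y>0$ define
\[
I(Y)=\frac{\sqrt k}{\rho_0}\int_0^\infty\!\!\int_0^\infty
h(r,\rho)\,r^{-it}\chi\Big(\log\frac rY\Big)\chi(10\sigma)\,\frac{\mathrm{d}r}r\dd\rho .
\]

\begin{lemma}\label{afe}
For $t\ge5k$ we have
\begin{itemize}
\item[(i)] $\displaystyle|L(\tfrac12-it,f)|\ll
\frac{\sqrt t}M\sum_{j\ge0}|I(e^jN^{-\frac12})|$;
\item[(ii)] $\displaystyle\frac{\sqrt t}M|I(Y)|\ll
\Big(\frac tY\Big)^{\frac12}\log\Big(2+\frac tY\Big)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $s=\frac k2-it$. Rotating the path in Hecke's integral, we find that
\[
\int_0^\infty h(r,\rho)r^{-it}\,\frac{\mathrm{d}r}r=\omega\,\cN(\rho)L(\tfrac12-it,f),
\qquad
\cN(\rho)=\frac{|\Gamma(s)|\,e^{t(\frac\pi2-\vartheta)}(\sin\vartheta)^{\frac k2}}
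{(2\pi)^{\frac k2}\|f\|},
\]
where $|\omega|=1$ and $\omega$ does not depend on $\rho$. At $\rho=\rho_0$ we have
$\sin\vartheta=k/(2|s|)$ and $|\arg s|=\frac\pi2-\vartheta$, so Stirling's formula gives
$\cN(\rho_0)\asymp M/\sqrt t$. Since $\cN'/\cN=\frac k2(\rho_0-\rho)/(1+\rho^2)$, the
same estimate holds for $\cN(\rho)$ whenever $|\sigma|\le\frac1{10}$. The integer
translates of $\chi$ sum to $1$, and hence
\[
\Big|\sum_{j\in\Z}I(e^jN^{-\frac12})\Big|\asymp\frac M{\sqrt t}|L(\tfrac12-it,f)|.
\]
By \eqref{fricke}, $h(1/(Nr),\rho)=\omega_f\overline{h(r,\rho)}$, so the terms $j$ and
$-j$ have the same modulus. This proves (i).

For (ii), write $W(y)=y^{\frac k2}e^{-2\pi y}/\|f\|$, so that
\[
h(r,\rho)=e^{ik\vartheta/2}\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}
W(nr\sin\vartheta)e(nr\cos\vartheta).
\]
The function $W$ is unimodal, and with $v=4\pi y/k$ we have
$W(y)=M(ve^{1-v})^{\frac k2}\ll M(1+v)^{-1}$. In the $n$th term of $I(Y)$ we have
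$v\asymp nY/t$, and the phase $2\pi nr\cos\vartheta-t\log r$ has second derivative
$\asymp t/Y^2$. The second derivative test therefore gives
\[
I(Y)\ll\frac M{\sqrt t}\sum_{n\ge1}\frac{d(n)}{\sqrt n}\Big(1+\frac{nY}t\Big)^{-1},
\]
and (ii) follows.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{s:proof}
\subsection{Initial reduction}
For $|t|<5k$, the estimate \eqref{main1} follows from convexity. Passing to the dual
form if necessary, it is thus enough to bound $L(\frac12-it,f)$ for $t\ge5k$. Let
$\Lambda$ be a parameter with $10\le\Lambda\le\rho_0$, and put
\[
\Xi=\frac t{Nk^{3/2}},\qquad
K=\frac t{Nk\Lambda}=\frac{\rho_0}{2N\Lambda},\qquad
\cV=\frac{\rho_0}{\sqrt k\,\Lambda}.
\]

Let $G=\mathrm{SL}_2(\R)$ and $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$.
Given $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$, let
$x,y,r,\vartheta,\rho,\sigma$ be the quantities attached to $z=gi$, and put
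$\psi=\vartheta+2\arg(ci+d)\in\R/4\pi\Z$. Then $(r,\rho,\psi)$ are coordinates on $G$,
\[
\mathrm{d}g=\frac{\mathrm{d}x\dd y}{y^2}\dd\psi=\frac{\mathrm{d}r}r\dd\rho\dd\psi
\]
is a Haar measure, and
\begin{equation}\label{Q}
\rho=ac+bd,\qquad
Q(g):=(ai+b)(ci+d)=\sqrt{1+\rho^2}\,e^{i\psi}.
\end{equation}
We represent $\psi$ by a number in $(-2\pi,2\pi]$. Primed letters will refer to a
second element $g'$. Elements of $\Gamma$ are written
$\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$, and
$\xi(\gamma)=\xi(D)$.

The function $\phi(g)=f(gi)(ci+d)^{-k}/\|f\|=h(r,\rho)e^{-ik\psi/2}$ satisfies
$\phi(\gamma g)=\xi(\gamma)\phi(g)$ and $\int_{\Gamma\backslash G}|\phi|^2\dd g=2\pi$.
Define
\[
\Psi(g)=\chi\Big(\log\frac rY\Big)\chi(10\sigma)\chi(\Lambda\psi)\,r^{it}e^{-ik\psi/2},
\qquad
P(g)=\sum_{\gamma\in\Gamma}\overline{\xi(\gamma)}\Psi(\gamma g),
\]
and let $E(Y)=\cV^{-1}\int_{\Gamma\backslash G}|P|^2\dd g$. Then
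$\cV I(Y)=\int_G\phi\overline\Psi\dd g=\int_{\Gamma\backslash G}\phi\overline P\dd g$,
so Cauchy's inequality and Lemma~\ref{norm} give
\[
\frac t{M^2}|I(Y)|^2\ll\frac{tE(Y)}{M^2\cV}\ll\cC^\eps Nk\Lambda\,E(Y).
\]
We use this for $Y\le K$, and Lemma~\ref{afe}(ii) for $Y>K$. As $t/K=Nk\Lambda$,
we obtain
\begin{equation}\label{reduction}
|L(\tfrac12-it,f)|^2\ll\cC^\eps Nk\Lambda
\Big(1+\sup_{N^{-1/2}\le Y\le K}E(Y)\Big),
\end{equation}
an empty supremum being $0$. For the rest of the paper we fix $Y$ with
$N^{-\frac12}\le Y\le K$. Our aim is to prove that $E(Y)\ll t^\eps$ with $\Lambda$ as
small as we can.

\subsection{Counting pairs of sheets}
The support of $\Psi$ lies inside the compact set
\[
\cR=\big\{g\in G:|\log(r/Y)|\le2,\ |\sigma|\le\tfrac15,\ |\psi|\le2/\Lambda\big\},
\]
which has measure $\asymp\cV$. On $\cR$ we have $\frac45\le\rho_0/\rho\le\frac65$,
$x\asymp Y$ and $y\asymp Y/\rho_0$. For a function $H$ on $\cR\times\cR$, extended by
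zero, put
\begin{equation}\label{bracket}
\langle H\rangle=\frac1\cV\int_{\Gamma\backslash G}\sum_{g,g'\in\Gamma g_0}H(g,g')\dd g_0
=\frac1\cV\sum_{\gamma\in\Gamma}\int_GH(g,\gamma g)\dd g .
\end{equation}
This defines a measure on pairs $(g,g')$ in $\cR$ with $g'=\gamma g$ for some
$\gamma\in\Gamma$. A list of conditions inside the brackets stands for its indicator
function.

\begin{lemma}\label{count}
Let $\gamma\in\Gamma$, $m=-BC$ and $\eps_1,\eps_2>0$.
\begin{itemize}
\item[(i)] If $g$ and $g'=\gamma g$ lie in $\cR$, then $m\ge0$ and
\[
m\le\sqrt{(1+\rho^2)(1+\rho'^2)}\,\sin^2\frac{\psi-\psi'}2\le m+\frac1{24}.
\]
\item[(ii)] If $m\ge1$, the set of $g\in\cR$ for which $g'=\gamma g\in\cR$ and
$|\rho'/\rho-1|\le\eps_1$ has measure $O(\cV\eps_1m^{-\frac12})$.
\item[(iii)] We have
$\big\langle|\rho'/\rho-1|\le\eps_1,\ \Lambda|\psi-\psi'|\le\eps_2\big\rangle
\ll1+\eps_1Y+t^\eps\eps_1\eps_2K$.
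\end{itemize}
\end{lemma}
\begin{proof}
Direct calculation gives
\begin{equation}\label{rhoprime}
\rho'=\frac{ACr+BD/r}{\sin\vartheta}+(AD+BC)\rho,
\qquad
\frac{Q(g')}{Q(g)}=ACz+(AD+BC)+\frac{BD}z .
\end{equation}
Take real and imaginary parts in the second identity, and use \eqref{Q} together with
$AD+BC=1-2m$ and $1+\rho^2=(\sin\vartheta)^{-2}$. This yields
\begin{align}
\sqrt{(1+\rho^2)(1+\rho'^2)}\cos(\psi'-\psi)&=\rho\rho'+1-2m,\label{re}\\
\sqrt{(1+\rho^2)(1+\rho'^2)}\sin(\psi'-\psi)&=r\,\frac{\partial\rho'}{\partial r}.\label{im}
\end{align}
If $\rho=\sinh\lambda$ and $\rho'=\sinh\lambda'$, then by \eqref{re} the middle
expression in (i) equals $m+\sinh^2\frac{\lambda-\lambda'}2$. Since
$|\lambda-\lambda'|\le|\log(\rho/\rho')|\le\log\frac32$, this proves (i).

If $m\ge1$, then (i) gives $\rho_0|\psi-\psi'|\asymp\sqrt m$, and so
$|r\,\partial\rho'/\partial r|\asymp\rho_0\sqrt m$ by \eqref{im}. For fixed $\rho$, the
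function $r\mapsto\rho'$ takes each value at most twice. Hence, for fixed $\rho$ and
$\psi$, the admissible values of $\log r$ have measure $O(\eps_1m^{-\frac12})$, which
proves (ii).

In (iii), the matrices with $m\ge1$ satisfy $N\mid m$ and
$m\ll\min(\eps_2NK,t)^2$. Each such $m\ge2$ arises from
$O(d(m)d(m-1))=O(t^\eps)$ matrices. For $m=1$ we use
\begin{equation}\label{jfactor}
|A-Cz'|^{-1}=|Cz+D|=(y/y')^{\frac12}\asymp1 .
\end{equation}
In this case $|C|=1$ and $AD=0$, so \eqref{jfactor} forces $Y\asymp1$ and then
$A,D\ll1$. By (ii), the terms with $m\ge1$ therefore contribute
$O(t^\eps\eps_1\eps_2K)$. If $m=0$, we may suppose that $A=D=1$. By
\eqref{rhoprime}, either $C=0$ and $B\ll\eps_1Y$, or $B=0$ and $C\ll\eps_1/Y$. Since
$N\mid C$ and $NY^2\ge1$, there are $O(1+\eps_1Y)$ such matrices, and each
contributes $O(1)$.
\end{proof}

Taking $\eps_1\asymp k^{-\frac12}$ and $\eps_2=4$, we see that
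\begin{equation}\label{total}
E(Y)\le\langle1\rangle\ll t^\eps(1+Kk^{-\frac12}).
\end{equation}
If $\Xi$ is bounded, then \eqref{reduction} and \eqref{total} with $\Lambda=10$ prove
the theorem. We may therefore assume that $\Xi$ exceeds a large absolute constant. Put
$\eta=10^{-11}$, and define $F$, $\Lambda$, $w$ and $\nu$ by
\begin{equation}\label{params}
\Xi=F^{30+\eta},\qquad\Lambda=F^{20},\qquad w=F^\eta,\qquad\nu=w^{-2}.
\end{equation}
Then $K=w\sqrt{k\Lambda}$. In particular $\rho_0=2NK\Lambda\ge\Lambda$, as required, and
$\langle1\rangle\ll t^\eps wF^{10}$.

\subsection{Quadratic phases}
For $g\in\cR$ define
\[
\alpha=\frac{\rho_0}\rho\Lambda\psi\in[-3,3]
\quad\text{and}\quad
\beta=\sigma\sqrt{\frac\Lambda{4\pi F}} .
\]
The inequality $|\beta-\beta'|\le\Delta$ implies that
$\rho'/\rho-1\ll\Delta\sqrt{F/(k\Lambda)}=\Delta w\sqrt F/K$. As $Y\le K$,
Lemma~\ref{count}(iii) gives
\begin{equation}\label{B1}
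\big\langle|\beta-\beta'|\le\Delta\big\rangle\ll1+t^\eps w\sqrt F\Delta
\quad\text{for all }\Delta>0 .
\end{equation}
If both $|\alpha-\alpha'|$ and $|\beta-\beta'|$ are at most $F^{-\frac14}$, then also
$\Lambda|\psi-\psi'|\ll F^{-\frac14}$. Hence
\begin{equation}\label{B2}
\big\langle|\alpha-\alpha'|\le F^{-\frac14},\ |\beta-\beta'|\le F^{-\frac14}\big\rangle
\ll t^\eps w\quad\text{if }Y\le KF^{-\frac14}.
\end{equation}

\begin{lemma}\label{local}
Let $U=\sqrt{4\pi F\Lambda/k}$ and $|v|\le1$. If $g\notin\cR$ then $\Psi(gn(Uv))=0$,
while if $g\in\cR$ then
\[
\Psi(gn(Uv))=e^{ikUv/2}\,\Psi(g)\,e\big(F(\beta v-\tfrac12\alpha v^2)\big)+O(F^{-8}).
\]
\end{lemma}
\begin{proof}
Let a dot denote differentiation along $u\mapsto gn(u)$. From \eqref{Q} we get
$\dot\rho=\Im Q$, $\dot Q=i(\rho-Q)$ and $\dot z/z=1/Q$. In coordinates,
\[
\dot\rho=\sqrt{1+\rho^2}\sin\psi,\qquad
\dot\psi=\frac{\rho\cos\psi}{\sqrt{1+\rho^2}}-1,\qquad
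\frac{\dot r}r=\frac{\cos\psi}{\sqrt{1+\rho^2}} .
\]
On $\cR$, where $\rho\gg\Lambda$, it follows that $\dot\rho/\rho=\psi+O(\Lambda^{-3})$,
that
\[
\dot\sigma=-\frac{\sqrt k}\Lambda\big(\alpha+O(\Lambda^{-2})\big),
\]
and that the derivatives of $\log r$, $\Lambda\psi$ and $\alpha$ are
$O(\Lambda^{-1})$. So in time $2U$ each of $\log r$, $\sigma$, $\Lambda\psi$ and $\alpha$
changes by $O(\sqrt{F/\Lambda})$, as long as we stay in $\cR$. Consequently a segment
$\{gn(u):|u|\le U\}$ that meets $\supp\Psi$ is contained in $\cR$, and $|\Psi|$ varies
along it by $O(\sqrt{F/\Lambda})$. For any other segment there is nothing to prove.

The phase $\Phi=t\log r-\frac k2\psi$ of $\Psi$ satisfies
\[
\dot\Phi=\frac k2+\frac k2(\rho_0-\rho)\frac{\cos\psi}{\sqrt{1+\rho^2}}
=\frac k2+\frac{\sqrt k}2\sigma+O(\sqrt k\Lambda^{-2}).
\]
Integrating, we find for $|u|\le U$ that
\[
\Phi(gn(u))=\Phi(g)+\frac k2u+\frac{\sqrt k}2\sigma u-\frac k{4\Lambda}\alpha u^2
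+O(F^{\frac32}\Lambda^{-\frac12}),
\]
with $\sigma$ and $\alpha$ evaluated at $g$. Now put $u=Uv$.
\end{proof}

By right invariance of the measure,
$E(Y)=\frac1{2\cV}\int_{\Gamma\backslash G}\int_{-1}^1|P(gn(Uv))|^2\dd v\dd g$.
We insert Lemma~\ref{local} here. The error term contributes
$O(F^{-16}\langle1\rangle)=O(t^\eps)$. In the main term we majorize the indicator
function of $[-1,1]$ by a multiple of $e^{-\pi v^2}$ and open the square. This gives
\begin{equation}\label{gram}
E(Y)\ll t^\eps+\big\langle\xi(\gamma)\Psi(g)\overline{\Psi(g')}\,
\cG(\alpha-\alpha',\beta-\beta')\big\rangle,
\end{equation}
where, for real $a$ and $b$,
\[
\cG(a,b)=\int_\R e^{-\pi v^2}e\big(F(bv-\tfrac12av^2)\big)\dd v
=(1+iFa)^{-\frac12}\exp\Big(-\frac{\pi F^2b^2}{1+iFa}\Big).
\]

Fix a smooth function $\omega:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes
outside $[-2,2]$, and let
\[
\Omega(a,b)=(ia)^{-\frac12}e^{-\pi b^2/a^2}\big(1-\omega(a/\nu)\big)\omega(2\nu b).
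\]
This is supported where $|a|\ge\nu$ and $|b|\le1/\nu$, and it satisfies $\Omega\ll w$
and $\nabla\Omega\ll w^3$. Define
\[
S=\Big\langle\xi(\gamma)\Psi(g)\overline{\Psi(g')}\,\Omega(\alpha-\alpha',\beta-\beta')\,
e\Big(\frac{F(\beta-\beta')^2}{2(\alpha-\alpha')}\Big)\Big\rangle .
\]

\begin{lemma}\label{toS}
We have $E(Y)\ll t^\eps+F^{-\frac12}|S|$.
\end{lemma}
\begin{proof}
Put $\cG_0(a,b)=\cG(a,b)-F^{-\frac12}\Omega(a,b)e(Fb^2/2a)$, and take
$a=\alpha-\alpha'\in[-6,6]$ and $b=\beta-\beta'$. By \eqref{gram}, it suffices to
show that $\langle|\cG_0|\rangle\ll t^\eps$. We always have
\[
\cG_0\ll|\cG|=(1+F^2a^2)^{-\frac14}\exp\Big(-\frac{\pi b^2}{a^2+F^{-2}}\Big).
\]
We split the range $|a|\le2\nu$ into pieces
$\Delta/2<(a^2+F^{-2})^{\frac12}\le\Delta$, with $\Delta$ dyadic and
$F^{-1}\le\Delta\ll\nu$. On such a piece
$\cG_0\ll(F\Delta)^{-\frac12}e^{-b^2/\Delta^2}$. By \eqref{B1}, this range contributes
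\[
\ll\sum_\Delta(F\Delta)^{-\frac12}(1+t^\eps w\sqrt F\Delta)
\ll1+t^\eps w\sqrt\nu\ll t^\eps .
\]
If $|b|\ge1/(2\nu)$ then $\cG_0\ll F^{-11}$, which is acceptable because
$\langle1\rangle\ll t^\eps wF^{10}$. In the remaining range,
\[
-\frac{\pi F^2b^2}{1+iFa}=\frac{\pi iFb^2}a-\frac{\pi b^2}{a^2}+O(F^{-1}\nu^{-5}),
\]
so that $\cG_0\ll F^{-1}$. By \eqref{B1}, this range has measure
$O(t^\eps w^3\sqrt F)$.
\end{proof}

\subsection{The large sieve and conclusion of the proof}
It remains to show that $S\ll t^\eps\sqrt F$. The trivial estimate misses this by a
small power of $w$. For $Y\le KF^{-\frac14}$ the required saving is supplied by the
following inequality, which we prove in Section~\ref{s:sieve}.

\begin{proposition}\label{sieve}
Let $F\ge1$ and $0<\nu\le1$. Let $\Omega:\R^2\to\C$ be supported in
$\{|a|\ge\nu,\ |b|\le1/\nu\}$, bounded by $1$, and Lipschitz with constant $1$. Let
$(\alpha_j,\beta_j)$ be a finite family of points of $[-3,3]\times\R$, and let $\cB$ be
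the number of pairs $(i,j)$ with $|\alpha_i-\alpha_j|\le F^{-\frac14}$ and
$|\beta_i-\beta_j|\le F^{-\frac14}$. Then, for any complex numbers $|c_j|\le1$,
\[
\sum_{i,j}c_i\overline{c_j}\,\Omega(\alpha_i-\alpha_j,\beta_i-\beta_j)\,
e\Big(\frac{F(\beta_i-\beta_j)^2}{2(\alpha_i-\alpha_j)}\Big)
\ll\nu^{-17}F^{\frac12-60\eta}\,\cB ,
\]
where $\eta=10^{-11}$ and the implied constant is absolute.
\end{proposition}

For larger $Y$, the translations in $\Gamma$ produce too many close pairs for this to be
useful. That case is treated in Section~\ref{s:cusp}.

\begin{proposition}\label{cusp}
With the parameters \eqref{params}, if $KF^{-\frac14}<Y\le K$ then
$S\ll t^\eps w^6F^{\frac12-\frac1{32}}$.
\end{proposition}

Suppose that $Y\le KF^{-\frac14}$, and write $S$ in the first form given in
\eqref{bracket}. For each $g_0$, apply Proposition~\ref{sieve} to the points
$(\alpha,\beta)$ belonging to the elements $\gamma g_0\in\cR$, with coefficients
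$\overline{\xi(\gamma)}\Psi(\gamma g_0)$ and with $\Omega$ divided by a multiple of
$w^3$. Integrating over $g_0$ and using \eqref{B2}, we obtain
\[
S\ll t^\eps w^3\nu^{-17}F^{\frac12-60\eta}w=t^\eps F^{\frac12-22\eta}.
\]
Together with Proposition~\ref{cusp}, this shows that $S\ll t^\eps\sqrt F$ for all
$Y$ under consideration. Lemma~\ref{toS} gives $E(Y)\ll t^\eps$, and so
\eqref{reduction} becomes
\[
|L(\tfrac12-it,f)|\ll\cC^\eps(Nk)^{\frac12}\,\Xi^{\frac{10}{30+\eta}} .
\]
Since $\frac{10}{30+\eta}<\frac13-10^{-13}$, this proves \eqref{main1}. Finally,
$(Nk)^{\frac12}\Xi^{\frac13}=(Nt^2)^{\frac16}$, whence \eqref{main2}. \qed

\section{Proof of Proposition~\ref{sieve}}\label{s:sieve}
The notation of this section is independent of that used for $G$. On a pair of small
squares, we shall expand the phase as a bilinear form in monomials. H\"older's
inequality and the double large sieve then give a saving, provided that the sums of
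these monomials spread over more than the square root of the number of available
cells. We begin by showing that they do.

\subsection{A mean value estimate}
Let $v>0$ be smaller than a suitable absolute constant. All squares have sides parallel
to the axes. Call a finitely supported complex measure $\mu$ on $[-1,1]^2$
\emph{regular} if $|\mu|(Q)\le r^2$ for every square $Q$ of side $r\ge v^{19}$.

For a monomial $p=x^my^i$ with $0\le i\le2$, put $\wt p=2m+i$. Let $\cM$ be the set of
these monomials with $1\le\wt p\le100$, and put $T_p=v^{\wt p-100}$. The set $\cM$
contains one monomial of each odd weight and two of each even weight. Thus
$\#\cM=150$, and $\frac12\wt p\le\deg p\le51$ for $p\in\cM$. We record that
\begin{equation}\label{sums}
\sum_{p\in\cM}(100-\wt p)=7400,\qquad
\sum_{p\in\cM}\min(100-\wt p,\,3\wt p)=5624 .
\end{equation}
Write $\mathbf p(z)=(p(z))_{p\in\cM}$ for $z\in\R^2$, and set $h=4000$ and $s=24h$.
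For a positive measure $\mu$, let $J(\mu)$ be the $\mu^{\otimes2s}$-measure of the set of
solutions of
\begin{equation}\label{system}
\Big|\sum_{l=1}^s\big(p(z_l)-p(z_l')\big)\Big|\le T_p^{-1}\quad\text{for all }p\in\cM .
\end{equation}

\begin{lemma}\label{energy}
If $\mu$ is positive and regular, then $J(\mu)\ll v^{5624}$.
\end{lemma}
\begin{proof}
We first note that the image of Lebesgue measure on $([-2,2]^2)^{2h}$ under
\begin{equation}\label{hsum}
(z_1,z_1',\dots,z_h,z_h')\mapsto\sum_{l=1}^h\big(\mathbf p(z_l)-\mathbf p(z_l')\big)
\end{equation}
has bounded support and bounded density. Indeed, van der Corput's estimate for
polynomial phases \cite[Proposition~2.1]{SW} gives
$\int_{[-2,2]^2}e(\theta\cdot\mathbf p(z))\dd z\ll|\theta|^{-1/51}$. The Fourier
transform of the image measure is therefore $O((1+|\theta|)^{-2h/51})$, which is
integrable over $\R^{150}$.

Let $R=\lceil v^{-1/4}\rceil$ and $\delta_j=2R^{-j}$. For $0\le j\le23$, partition
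$Q_0=[-1,1]^2$ into squares $Q_j$ of side $\delta_j$, and put
$\mu_{Q_j}=\delta_j^{-2}\mu|_{Q_j}$ and
$S_{Q_j}(\theta)=\int e(\theta\cdot\mathbf p)\dd\mu_{Q_j}$. Then $S_{Q_j}$ is the average
of $S_{Q_{j+1}}$ over the squares $Q_{j+1}\subset Q_j$. By repeated use of Jensen's
inequality, $|S_{Q_0}|^{2s}$ is at most the average of
$\prod_{j=0}^{23}|S_{Q_j}|^{2h}$ over all chains $Q_0\supset\dots\supset Q_{23}$. We
integrate this inequality against the Fourier transform of
$X\mapsto\prod_p\chi(T_pX_p/2)$, which is non-negative. It follows that, for some chain,
$J(\mu)$ is bounded by a constant times the measure of the set on which
\begin{equation}\label{chain}
\Sigma_{0,p}+\dots+\Sigma_{23,p}\ll T_p^{-1}\quad\text{for all }p\in\cM .
\end{equation}
Here $\Sigma_j=(\Sigma_{j,p})_p$ is a sum of the shape \eqref{hsum}, each of whose $2h$
variables carries the measure $\mu_{Q_j}$.

Move the origin to a point of $Q_{23}$. A translate of $p$ is a bounded linear
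combination of monomials dividing $p$. The constant term cancels in \eqref{hsum}, and
the other monomials $q$ lie in $\cM$ and have $T_q\ge T_p$. So \eqref{chain} still
holds, with a larger constant, and now $\Sigma_{j,p}\ll\delta_j^{\deg p}$. Put
\[
b_{j,p}=\max(T_p^{-1},\delta_j^{\deg p})\quad\text{for }0\le j\le24 .
\]
Once $\Sigma_0,\dots,\Sigma_{j-1}$ are given, \eqref{chain} confines $\Sigma_j$ to a box
with sides $O(b_{j+1,p})$.

To estimate the measure of this event, dilate the variables of $\Sigma_j$ by
$\delta_j^{-1}$, so that they lie in $[-1,1]^2$. The box then has sides
$O(b_{j+1,p}\delta_j^{-\deg p})$, and $b_{j+1,p}\delta_j^{-\deg p}\ge R^{-51}$. Since
$\delta_jR^{-51}\ge R^{-74}\ge v^{19}$, regularity shows that the dilated measure gives
each square of side $R^{-51}$ a mass no greater than its area. Moving each variable
within such a square changes the sum by $O(R^{-51})$. Hence, after enlarging the box by a
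constant factor, we may replace the dilated measure by Lebesgue measure on $[-2,2]^2$.
By the first paragraph, the event has measure
\[
\ll\prod_{p\in\cM}\min\big(1,b_{j+1,p}\delta_j^{-\deg p}\big)
=\prod_{p\in\cM}\frac{b_{j+1,p}}{b_{j,p}} .
\]
Multiplying these bounds for $0\le j\le23$, we get $J(\mu)\ll\prod_pb_{24,p}$. As
$\delta_{24}\asymp v^6$, we have $b_{24,p}\ll v^{\min(100-\wt p,\,3\wt p)}$, and the
lemma follows from \eqref{sums}.
\end{proof}

\subsection{A model bilinear form}
\begin{lemma}\label{model}
Let $c_0=2\cdot10^{-7}$. If $\mu$ and $\mu'$ are regular, then
\[
Z:=\iint e\Big(\pm v^{-99}\,\frac{v(y^2x'-y'^2x)-2yy'}{1+v^2xx'}\Big)
\dd\mu(x,y)\dd\mu'(x',y')\ll v^{c_0}.
\]
\end{lemma}
\begin{proof}
The map $p=x^my^i\mapsto p^*=x^{m+i-1}y^{2-i}$ is an involution of $\cM$ that preserves
weight. Expanding the denominator as a geometric series, we see that the phase equals
\[
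\sum_{p\in\cM}\kappa_pT_p\,p(z)p^*(z')+O(v),\qquad\kappa_p\in\{\pm1,\pm2\},
\]
where $z=(x,y)$ and $z'=(x',y')$. So $Z=Z_1+O(v)$, where $Z_1$ is formed with the
truncated phase. Applying H\"older's inequality with exponent $s$ in each of the two
variables in turn, we obtain
\[
|Z_1|^{s^2}\ll\bigg|\iint e\Big(\sum_{p\in\cM}\kappa_pT_p
\sum_{l=1}^sp(z_l)\sum_{l=1}^sp^*(z_l')\Big)\dd\lambda\dd\lambda'\bigg|
\]
for some complex measures with $|\lambda|=|\mu|^{\otimes s}$ and
$|\lambda'|=|\mu'|^{\otimes s}$.

The double large sieve \cite[Lemma~2.4]{BI} states that, for finite families of vectors
in $\R^n$ with $|\mathbf x_i|\le X_i$ and $|\mathbf y_i|\le Y_i$,
\[
\Big|\sum_{\mathbf x,\mathbf y}a_{\mathbf x}b_{\mathbf y}e(\mathbf x\cdot\mathbf y)\Big|^2
\ll_n\prod_{i=1}^n(1+X_iY_i)
\sum_{\substack{\mathbf x,\mathbf x'\\|\mathbf x_i-\mathbf x_i'|\le1/Y_i}}|a_{\mathbf x}a_{\mathbf x'}|
\sum_{\substack{\mathbf y,\mathbf y'\\|\mathbf y_i-\mathbf y_i'|\le1/X_i}}|b_{\mathbf y}b_{\mathbf y'}| .
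\]
We use it with $X_p=s$ and $Y_p=2sT_p$. By \eqref{sums} and Lemma~\ref{energy},
\[
|Z_1|^{2s^2}\ll J(|\mu|)J(|\mu'|)\prod_{p\in\cM}T_p\ll v^{2\cdot5624-7400}=v^{3848}.
\]
Since $s=96000$, we have $3848/(2s^2)>c_0$.
\end{proof}

\subsection{Reduction to the model}
We now prove the proposition. Put $v=F^{-1/101}$ and $\Delta=F^{-\frac14}$. Tile the
plane by \emph{small squares} $q$ of side $\Delta$, and let $n_q$ be the number of our
points in $q$, so that $\sum n_q^2\le\cB$. Because of the support of $\Omega$, each small
square interacts with $O(\nu^{-1}\Delta^{-2})$ occupied ones. The sum is therefore
$O(\nu^{-1}F^{\frac12}\cB)$. This suffices unless $v$ is small and $\nu\ge v$, as we now
assume.

Group the small squares into \emph{large squares} $Q$ of a common side
$u\in[v\nu^3/20,v\nu^3/10]$, and put
\[
m_Q=\frac u\Delta\Big(\sum_{q\subset Q}n_q^2\Big)^{\frac12}.
\]
By Cauchy's inequality, $Q$ contains at most $m_Q$ points. We claim that each pair
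$(Q,Q')$ contributes
\begin{equation}\label{claim}
\ll\nu^{-16}v^{c_0/3}m_Qm_{Q'} .
\end{equation}
This will finish the proof, because each large square interacts with
$O(\nu^{-1}u^{-2})$ others, $\sum m_Q^2\le u^2F^{\frac12}\cB$, and $c_0/303>60\eta$.

Let $(\alpha_0,\beta_0)$ and $(\alpha_0',\beta_0')$ be the centres of $Q$ and $Q'$, and
put $d=\alpha_0-\alpha_0'$. We may assume that $\nu/2\le|d|\le7$ and
$|\beta_0-\beta_0'|\le2/\nu$. At a cost of $O(um_Qm_{Q'})$, we replace $\Omega$ by its
value at the difference of the centres. Next let $H=v^{-c_0/3}$, and discard the points
of those $q\subset Q$ for which $n_q>Hm_Q(\Delta/u)^2$. By the definition of $m_Q$, at
most $m_Q/H$ points are lost, which is acceptable for \eqref{claim}. We do the same in
$Q'$. After this,
\begin{equation}\label{spread}
\text{a square of side $r\ge\Delta$ contains $O(Hm_Qr^2u^{-2})$ of the points in $Q$,}
\end{equation}
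and likewise for $Q'$.

Put $\ell=(\beta_0-\beta_0')/d$. For $(\alpha,\beta)\in Q$ let
\[
X_1=\frac{\alpha-\alpha_0}d,\qquad X_2=\beta-\beta_0-\ell(\alpha-\alpha_0),
\]
and define $X_1',X_2'$ on $Q'$ by the same formulas, using the centre of $Q'$ and the same
$d$ and $\ell$. Then $|X_1|,|X_1'|\le v/10$ and $|X_2|,|X_2'|\le v\nu/4$, and
\[
\frac{(\beta-\beta')^2}{\alpha-\alpha'}
=\ell^2(\alpha-\alpha')+2\ell(X_2-X_2')+\frac{(X_2-X_2')^2}{d(1+X_1-X_1')} .
\]
With $\varpi=v\sqrt{2|d|}\ge v\nu$, define points of $[-1,1]^2$ by
\[
(x,y)=\frac1{1+X_1}\Big(\frac{X_1}v,\frac{X_2}\varpi\Big),\qquad
(x',y')=\frac1{1-X_1'}\Big(\frac{X_1'}v,\frac{X_2'}\varpi\Big).
\]
Since $1+X_1-X_1'=(1+X_1)(1-X_1')(1+v^2xx')$, we have the identity
\[
\frac{(X_2-X_2')^2}{1+X_1-X_1'}=\frac{X_2^2}{1+X_1}+\frac{X_2'^2}{1-X_1'}
+\varpi^2\,\frac{v(y^2x'-y'^2x)-2yy'}{1+v^2xx'} .
\]
Moreover $F\varpi^2/(2|d|)=v^{-99}$. Thus our phase is that of Lemma~\ref{model}, apart
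from terms that depend on only one of the two points, and we absorb those into the
coefficients.

The map $(x,y)\mapsto(\alpha,\beta)$ has Lipschitz constant $O(v/\nu)$ on $[-1,1]^2$, and
$v^{20}\ge\Delta$. So by \eqref{spread}, a square of side $r\ge v^{19}$ in the
$(x,y)$-plane contains
\[
\ll Hm_Q\Big(\frac{vr}{\nu u}\Big)^2\ll H\nu^{-8}m_Qr^2
\]
of the points. The same holds for $Q'$. The two measures given by our coefficients
therefore become regular on division by suitable multiples of $H\nu^{-8}m_Q$ and
$H\nu^{-8}m_{Q'}$. Lemma~\ref{model} bounds the sum by
$O(H^2\nu^{-16}v^{c_0}m_Qm_{Q'})$, which is \eqref{claim}. \qed

\section{Proof of Proposition~\ref{cusp}}\label{s:cusp}
We return to the notation of Section~\ref{s:proof}. The hypothesis gives
$Y>KF^{-\frac14}\ge\sqrt k\,F^{\frac{39}4}$. Put $J=\lceil F^{\frac18}\rceil$.

\subsection{Shifting by translations}
Let $g\in\cR$ and $|j|\le J$. Replacing $g$ by $n(j)g$ replaces $z$ by $z+j$ and leaves
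$\psi-\vartheta$ unchanged. It therefore multiplies $\rho$ by $1+j/x$, and changes each
of $\log r$, $\sigma$, $\Lambda\psi$ and $\alpha$ by $O(\sqrt kJ/Y)=O(F^{-9})$. Also
\[
\beta(n(j)g)=\beta(g)-j\tau+O(F^{-9}),\qquad
\tau=\sqrt{\frac{k\Lambda}{4\pi F}}\,\frac{\rho_0}{\rho x}
\asymp\frac K{w\sqrt FY}\ll F^{-\frac14}.
\]

Neither the functional \eqref{bracket} nor the factor $\xi(\gamma)$ is affected when
$(g,g')$ is replaced by $(n(j)g,n(j')g')$ with $j,j'\in\Z$. We average $S$ over
$1\le j,j'\le J$. Write $a=\alpha-\alpha'$ and $b=\beta-\beta'$. A pair $(g,g')$ can
contribute to the average only if it belongs to
\[
\cD=\{(g,g')\in\cR\times\cR:|a|\ge\nu/2,\ |b|\le2/\nu\},
\]
and $\langle\cD\rangle\ll t^\eps w^3\sqrt F$ by \eqref{B1}. On $\cD$, the shift changes
$\Omega$ by $O(w^3F^{-\frac18})$ and turns the phase into
\[
\frac{F(b-j\tau+j'\tau')^2}{2a}+O(F^{-7}).
\]
The only part of the main term that involves both $j$ and $j'$ is $\pm\theta jj'$, where
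\begin{equation}\label{thetasize}
\theta=\frac{F\tau\tau'}{|a|}\asymp\frac{K^2}{w^2Y^2|a|},
\quad\text{so that}\quad w^{-2}\ll\theta\ll F .
\end{equation}

We now show that $\theta$ is essentially a function of $B$ and $C$. On $\cD$ we have
$|\rho'/\rho-1|\le\eps_1$ for some $\eps_1\asymp w^3\sqrt F/K\ll F^{-9}$, and hence
$a=\frac{\rho_0}\rho\Lambda(\psi-\psi')+O(F^{-9})$. Since
$\rho_0/\Lambda=2NK\ge F^{10}$, Lemma~\ref{count}(i) shows that $m\gg F^{19}$ and
\[
|a|=\frac{2\Lambda\rho_0\sqrt m}{\rho^2}\big(1+O(F^{-8})\big).
\]
By \eqref{jfactor} we have $D=-Cx+O(1)$ and $A=Cx'+O(1)$, so that
$m=1-AD=C^2xx'(1+O(1/Y))$. Combining these estimates, we find that
\begin{equation}\label{thetagamma}
\theta=\frac t{4\pi xx'\sqrt m}\big(1+O(F^{-8})\big)=\theta_\gamma+O(F^{-7}),
\qquad\theta_\gamma=\frac{t|C|^{\frac12}}{4\pi|B|^{\frac32}} .
\end{equation}
We also see that
\begin{equation}\label{ranges}
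\sqrt m\asymp|C|Y,\qquad|B|\asymp|C|Y^2,\qquad0<|C|\ll NK/Y .
\end{equation}

Let $\|\cdot\|$ denote the distance to the nearest integer. For coefficients bounded by
$1$, Cauchy's inequality gives
\[
\Big|\frac1{J^2}\sum_{j,j'\le J}c_jc'_{j'}e(\pm\theta_\gamma jj')\Big|^2
\ll\frac1J+\frac1{J^2}\sum_{l=1}^J\min\Big(J,\frac1{\|l\theta_\gamma\|}\Big)\ll Z_\gamma,
\]
where
\[
Z_\gamma=J^{-\frac12}+J^{-1}\#\{1\le l\le J:\|l\theta_\gamma\|\le J^{-\frac12}\}.
\]
Since $\Omega\ll w$, a second application of Cauchy's inequality yields
\begin{equation}\label{Scusp}
S\ll w^3F^{-\frac18}\langle\cD\rangle
+w\,\langle\cD\rangle^{\frac12}\langle1_\cD Z_\gamma\rangle^{\frac12}.
\end{equation}

\subsection{The distribution of $\theta_\gamma$}
Fix $l\le J$ and a value of $C$ that occurs in $\cD$, and put $B_0=|C|Y^2\ge F^{19}$.
For $|B|\asymp B_0$, the quantity $\theta_\gamma$ is a monotonic function of $|B|$, of
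size $\Theta=t/(|C|Y^3)$ and with derivative of size $\Theta/B_0$. By
\eqref{thetasize} and \eqref{thetagamma}, $w^{-2}\ll\Theta\ll F$. The number of such $B$
with $\|l\theta_\gamma\|\le J^{-\frac12}$ is therefore
\[
\ll(1+l\Theta)\Big(1+\frac{B_0}{J^{\frac12}l\Theta}\Big)\ll w^2J^{-\frac12}B_0 .
\]
Each pair $(B,C)$ belongs to $O(t^\eps)$ matrices $\gamma$. By Lemma~\ref{count}(ii) and
\eqref{ranges},
\[
\big\langle(g,g')\in\cD,\ \|l\theta_\gamma\|\le J^{-\frac12}\big\rangle
\ll t^\eps\sum_{\substack{0<|C|\ll NK/Y\\N\mid C}}
\frac{w^2|C|Y^2}{J^{\frac12}}\cdot\frac{\eps_1}{|C|Y}
\ll t^\eps w^2J^{-\frac12}\eps_1K .
\]
As $\eps_1K\asymp w^3\sqrt F$, it follows that
$\langle1_\cD Z_\gamma\rangle\ll t^\eps w^5J^{-\frac12}\sqrt F$. Inserting this into
\eqref{Scusp}, we conclude that
\[
S\ll t^\eps\sqrt F\big(w^6F^{-\frac18}+w^5J^{-\frac14}\big)
\ll t^\eps w^6F^{\frac12-\frac1{32}},
\]
as claimed. \qed

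\end{document}
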